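\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\Omega}
\newcommand{\lda}{\lambda}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{Infinitely many solutions to critical elliptic equations\\ of local and nonlocal type in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Brezis--Nirenberg problem in an arbitrary smooth bounded domain of $\R^6$ has infinitely many solutions for almost every $\lda>0$. More generally, we prove this for the critical equation involving $(-\Delta)^\sigma$ and a nonnegative potential whenever $n\ge2$ and $4\sigma\le n\le 6\sigma$, and for all $n\ge4\sigma$ if $\sigma\ge1/2$. The first range is the gap between the compactness theories of positive and of sign-changing solutions. No symmetry, convexity or non-degeneracy is assumed. The solutions tend to zero in $L^2$, while their energies tend to infinity. They are produced by a linking between a cycle in the configuration space of bubbles and the set of straight chains of bubbles with alternating signs.
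\end{abstract}

\section{Introduction}

Let $\om$ be a smooth bounded domain in $\R^n$. For $n\ge3$ and $\lda>0$, the Brezis--Nirenberg problem is
\be\label{eq:BN}
-\Delta u-\lda u=|u|^{\frac{4}{n-2}}u\quad\mbox{in }\om,\qquad u=0\quad\mbox{on }\pa\om.
\ee
Its existence theory goes back to Brezis--Nirenberg \cite{BN} and Capozzi--Fortunato--Palmieri \cite{CFP}. Since the equation is odd, one expects infinitely many solutions. Devillanova--Solimini \cite{DS} proved this for $n\ge7$, by showing that solutions of bounded energy do not blow up; see also Schechter--Zou \cite{SZ}. In dimension six they do blow up, even in a ball, and the bubble sits on top of a nontrivial solution; see Atkinson--Brezis--Peletier \cite{ABP} and Amadori--Gladiali--Grossi--Pistoia--Vaira \cite{AGGPV}.

For $4\le n\le6$, Devillanova--Solimini \cite{DS2}, Clapp--Weth \cite{CW} and Chen--Shioji--Zou \cite{CSZ} found a finite number of solutions in general domains, and Fortunato--Jannelli \cite{FJ} found infinitely many in symmetric domains. Recently Sun--Wei--Yang \cite{SWY} found infinitely many in the three dimensional ball. We refer to Li--Vaira--Wei--Wu \cite{LVWW} and He--Liu--Wei--Wu \cite{HLWW} for recent accounts of the low dimensional theory. Our first result concerns the borderline dimension.

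\begin{thm}\label{thm:1}
Let $\om\subset\R^6$ be any smooth bounded domain. Then \eqref{eq:BN} has infinitely many solutions for almost every $\lda>0$.
\end{thm}

Generally, let $n\ge2$, $0<\sigma<n/2$ and $p=\frac{n+2\sigma}{n-2\sigma}$. Denote by $\dot H^\sigma$ the completion of $C_c^\infty(\R^n)$ in the norm $\|u\|=\|(-\Delta)^{\sigma/2}u\|_{L^2(\R^n)}$, and by $H$ the closure of $C^\infty_c(\om)$ in $\dot H^\sigma$. We consider weak solutions of
\be\label{eq:main}
(-\Delta)^\sigma u-(a(x)+\lda)u=|u|^{p-1}u\quad\mbox{in }\om,\qquad u\in H,
\ee
where $0\le a\in C^1(\overline\om)$. If $\sigma$ is an integer, this is the polyharmonic Dirichlet problem. See Servadei--Valdinoci \cite{SV} and Gazzola \cite{Ga} for the existence of one nontrivial solution.

Two thresholds appear in the compactness theory of such equations. Niu--Peng--Xiong \cite{NPX} proved for $0<\sigma<1$ that nonnegative solutions are locally universally bounded if the potential is positive and $n\ge4\sigma$. Niu--Tang--Zhou \cite{NTZ} extended this to higher orders. On the other hand, as recalled in \cite{NPX}, compactness of sign-changing solutions was established only for $n>6\sigma$, in \cite{DS} for $\sigma=1$ and by Yan--Yang--Yu \cite{YYY} for the spectral fractional Laplacian. The multiplicity theorems of \cite{DS,YYY} inherit that restriction. We show that, for almost every $\lda$, the first threshold is enough for multiplicity.

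\begin{thm}\label{thm:2}
Let $n\ge2$ and $n\ge4\sigma$. If $\sigma<1/2$, suppose also that $n\le6\sigma$. Let $\om\subset\R^n$ be a smooth bounded domain and $0\le a\in C^1(\overline\om)$. Then for almost every $\lda>0$ there is a sequence of solutions $u_j$ of \eqref{eq:main} such that
\[
\int_\om u_j^2\to0\qquad\mbox{and}\qquad\int_\om|u_j|^{p+1}\to\infty.
\]
\end{thm}

Theorem \ref{thm:1} is the case $\sigma=1$, $n=6$, $a=0$. Theorem \ref{thm:2} covers the whole range $4\sigma\le n\le6\sigma$, for instance $(-\Delta)^{1/2}$ in dimensions two and three. It also covers $(-\Delta)^m$ in all dimensions $n\ge4m$. Our method leaves out a null set of parameters $\lda$, and it does not decide whether there are infinitely many solutions for those.

Although sign-changing solutions may blow up when $n\le6\sigma$, a weak form of compactness survives down to $n=4\sigma$. Let $\Sigma$ be the discrete set of Dirichlet eigenvalues of $(-\Delta)^\sigma-a$ in $\om$.

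\begin{thm}\label{thm:3}
Let $n\ge4\sigma$ and $\lda_i\to\lda\in(0,\infty)\setminus\Sigma$. Let $u_i$ be nontrivial solutions of \eqref{eq:main} with parameters $\lda_i$. If $\{u_i\}$ is bounded in $H$, then each of its weak limits is nontrivial.
\end{thm}

Theorem \ref{thm:3} is false for $\lda\in\Sigma$, because of bifurcation. It is also false for $\sigma=1$, $n=3$, as is shown by the positive solutions of \cite{BN} in a ball when $\lda_i$ decreases to a quarter of the first eigenvalue.

Let us describe the proof of Theorem \ref{thm:2}. Let $\beta$ be the energy of one bubble, and let $k$ be a large power of $2$. There are three steps.
\begin{itemize}
\item[1.] Put $k$ bubbles of the same size and of alternating signs on a line. They repel each other, and they must be very small in order to fit into $\om$. Hence their energy is at least $k\beta-o(1)$ as $k\to\infty$, locally uniformly in $\lda$.
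\item[2.] Put $k$ bubbles in a hierarchy of rotating pairs. This gives a family of functions with energy at most $k\beta+o(1)$, whose intersection number with the set of alternating chains is odd.
\item[3.] For a subcritical truncation of \eqref{eq:main}, we obtain a min-max value which is monotone in $\lda$ and has total variation $o(1)$. Its derivative controls the $L^2$ norm of a critical point. A version of Theorem \ref{thm:3} shows that this critical point does not disappear when the truncation is removed.
\end{itemize}
In particular, we never need to know which bubbles are lost in the limit.

Several ingredients have antecedents. Energy expansions near sums of bubbles go back to Bahri--Coron \cite{BC}; here they have to be uniform in the number of bubbles. That number was used as a large parameter, in symmetric settings, by Wei--Yan \cite{WY}. A few aligned bubbles of alternating signs in symmetric domains appear in Bartsch--D'Aprile--Pistoia \cite{BDP} and Pistoia--Rago--Vaira \cite{PRV}. Linking with collinear configurations was used for point vortices by Bartsch--Pistoia \cite{BP} and Kuhl \cite{K}. The cycle in step 2 is classical in the mod $2$ homology of configuration spaces; see Cohen \cite{Co}. Step 3 uses the monotonicity method of Struwe \cite{St} and Jeanjean \cite{J}. Finally, as in \cite{DS}, we treat boundary blow up points by dilating about an exterior point.

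The paper is organized as follows. In section \ref{sec:2}, we introduce the truncated problem and prove a Pohozaev type inequality. In section \ref{sec:3}, we study weak limits of its solutions. In section \ref{sec:4}, we estimate the energy near alternating chains. In section \ref{sec:5}, we establish the linking. Section \ref{sec:6} contains the proofs of the main theorems.

\section{A Pohozaev type inequality}\label{sec:2}

From now on $n\ge\max\{2,4\sigma\}$, and
\[
L=(-\Delta)^\sigma,\qquad \nu=n-2\sigma\ge1.
\]
We write $\langle\cdot,\cdot\rangle$ for the inner product of $\dot H^\sigma$, $|\cdot|_q$ for the norm of $L^q(\om)$, $H^s$ for $H^s(\R^n)$, and $\mathbf n$ for the outer unit normal of $\om$. On $H$, the norm $\|\cdot\|$ is equivalent to that of $H^\sigma$. We use two standard facts.
\begin{itemize}
\item[(F1)] $L$ is the sum of a classical pseudodifferential operator of order $2\sigma$ and a convolution with a smooth function. Off the diagonal, its kernel is a multiple, possibly zero, of $|x-y|^{-n-2\sigma}$.
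\item[(F2)] If $\varphi\in H$ and $L\varphi-(a+\lda)\varphi\in L^\infty(\om)$, then $\varphi$ is continuous in $\R^n$, and hence vanishes on $\pa\om$. This follows by bootstrapping the $L^q$ regularity of the Dirichlet problem; see Grubb \cite{Gr}.
\end{itemize}

Fix $p_0\in(1,p)$. For $T\in[1,\infty]$, let
\[
f_T(s)=\min\{|s|,T\}^{p-p_0}|s|^{p_0-1}s,\qquad F_T(s)=\int_0^sf_T.
\]
For $s>0$, the function $f_T(s)/s^{p_0}$ is nondecreasing and $f_T(s)/s^p$ is nonincreasing. Hence
\be\label{eq:AR}
(p_0+1)F_T(s)\le sf_T(s)\le(p+1)F_T(s)\le|s|^{p+1}.
\ee
Define on $H$
\[
I_{\lda,T}(u)=\frac12\|u\|^2-\frac12\int_\om(a+\lda)u^2-\int_\om F_T(u).
\]
Then $I_{\lda,T}\ge I_{\lda,\infty}$, and the critical points of $I_{\lda,\infty}$ are the solutions of \eqref{eq:main}. By \eqref{eq:AR},
\be\label{eq:bounded}
\frac{p_0-1}{2}\Big(\|u\|^2-\int_\om(a+\lda)u^2\Big)\le(p_0+1)I_{\lda,T}(u)-I_{\lda,T}'(u)u.
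\ee
If $T<\infty$, then $f_T$ has subcritical growth. It follows that every Palais--Smale sequence of $I_{\lda,T}$ which is bounded in $L^2$ has a convergent subsequence in $H$.

\begin{lem}\label{lem:poh}
Let $X\in C_c^\infty(\R^n;\R^n)$ satisfy $X\cdot\mathbf n\le0$ on $\pa\om$, and put $\mathcal D=X\cdot\nabla+\frac{\nu}{2n}\dv X$. The form
\[
Q(v,w)=-\langle\mathcal Dv,w\rangle-\langle v,\mathcal Dw\rangle,\qquad v,w\in C_c^\infty(\om),
\]
extends to a bounded form on $H$. Every critical point $u$ of $I_{\lda,T}$ satisfies
\be\label{eq:poh}
\int_\om\Big(X\cdot\nabla a+\frac{2\sigma}n(a+\lda)\dv X\Big)u^2+2\int_\om\Big(F_T(u)-\frac{uf_T(u)}{p+1}\Big)\dv X\le Q(u,u).
\ee
\end{lem}

\begin{proof}
The $L^2$ adjoint of $\mathcal D$ is $\mathcal D^*=-\mathcal D-\frac{2\sigma}n\dv X$. Thus $L\mathcal D+\mathcal D^*L=[L,\mathcal D]-\frac{2\sigma}n(\dv X)L$ has order $2\sigma$ by (F1), and $Q$ is bounded.

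Let $\phi_t$ be the flow of $X$, and $j_t=\det D\phi_t$. For $t\ge0$ we have $\phi_t(\om)\subset\om$. Define $u_t$ by $u_t\circ\phi_t=j_t^{-\nu/2n}u$. If $u\in C_c^\infty(\om)$, then $\pa_tu_t=-\mathcal Du_t$. Hence, for $0\le t\le1$,
\be\label{eq:flow}
\|u_t\|^2-\|u\|^2=\int_0^tQ(u_s,u_s)\,ds,\qquad\|u_t-u\|_{H^{-1}}\le Ct|u|_2.
\ee
By Gronwall's inequality and density, for every $u\in H$ the path $u_t$ is continuous in $H$ and satisfies \eqref{eq:flow}.

Let $u$ be a critical point. Since $0\le f_T'(s)\le p|s|^{p-1}$, we have for $w\in H$
\[
I_{\lda,T}(u+w)-I_{\lda,T}(u)\ge\frac12\|w\|^2-C\int_\om(1+|u|^{p-1})w^2-C\|w\|^{p+1}.
\]
As $|u|^{p-1}\in L^{n/2\sigma}$, the integral is a compact quadratic form on $H$. So the middle term is at least $-\frac14\|w\|^2-C(u)\|w\|^2_{H^{-1}}$. Taking $w=u_t-u$, we obtain $I_{\lda,T}(u_t)\ge I_{\lda,T}(u)-C(u)t^2$ for small $t>0$. On the other hand,
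\[
I_{\lda,T}(u_t)=\frac12\|u_t\|^2-\frac12\int_\om(a\circ\phi_t+\lda)j_t^{2\sigma/n}u^2-\int_\om F_T(j_t^{-\nu/2n}u)j_t.
\]
The right derivative of this expression at $t=0$ is therefore nonnegative. Since $\frac\nu{2n}=\frac1{p+1}$, this is \eqref{eq:poh}.
\end{proof}

The next estimate holds in the interior as well as at the boundary.

\begin{lem}\label{lem:local}
There exists $\va_0=\va_0(n,\sigma)>0$ with the following property. Let $V\in L^{n/2\sigma}(\om)$, and let $v\in H$ solve $Lv=Vv$ in $\om$. If $\|V\|_{L^{n/2\sigma}(\om\cap B_{2\rho}(x))}\le\va_0$, then
\[
\|\zeta v\|\le C\|v\|_{H^{-1}}\quad\mbox{for every }\zeta\in C_c^\infty(B_\rho(x)),
\]
where $C$ is independent of $v$ and $V$.
\end{lem}

\begin{proof}
Choose $\zeta_j\in C_c^\infty(B_{2\rho}(x))$, $j\ge0$, such that $\zeta_0=1$ in $B_\rho(x)$, $\zeta_{j+1}=1$ in the $c2^{-j}$ neighborhood of the support of $\zeta_j$, and $|\nabla^l\zeta_j|\le C_l2^{lj}$. We have
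\[
\|\zeta_jv\|^2=\int_\om V(\zeta_jv)^2+\big([L,\zeta_j]v,\zeta_jv\big).
\]
By the Sobolev inequality, the integral is at most $\frac12\|\zeta_jv\|^2$ if $\va_0$ is small. In the commutator we split $v=\zeta_{j+1}v+(1-\zeta_{j+1})v$. The commutator has order $2\sigma-1$, and its norm is controlled by finitely many derivatives of $\zeta_j$. Hence (F1) gives, for some $N$,
\[
\|\zeta_jv\|\le C2^{Nj}\big(\|\zeta_{j+1}v\|_{H^{\sigma-1}}+\|v\|_{H^{-1}}\big).
\]
By interpolation between $H^\sigma$ and $H^{-1}$, there is $N'$ such that for every $\delta>0$
\[
\|\zeta_jv\|\le\delta\|\zeta_{j+1}v\|+C_\delta2^{N'j}\|v\|_{H^{-1}}.
\]
Enlarging $N'$, we also have $\|\zeta_jv\|\le C2^{N'j}\|v\|$. The lemma follows by taking $\delta=2^{-N'-1}$ and iterating.
\end{proof}

\section{Weak limits of blow up solutions}\label{sec:3}

\begin{prop}\label{prop:nonzero}
Let $\lda_i\to\lda\in(0,\infty)\setminus\Sigma$ and $T_i\in[1,\infty]$. Let $u_i\neq0$ be critical points of $I_{\lda_i,T_i}$ which are bounded in $H$. Then $\liminf_{i\to\infty}|u_i|_2>0$.
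\end{prop}

\begin{proof}
Suppose that $|u_i|_2\to0$ along a subsequence. We pass to further subsequences without mention. Put $v_i=u_i/|u_i|_2$ and $V_i=f_{T_i}(u_i)/u_i$, with $V_i=0$ where $u_i=0$. Then
\be\label{eq:vi}
Lv_i=(a+\lda_i+V_i)v_i\quad\mbox{in }\om,\qquad0\le V_i\le|u_i|^{p-1}.
\ee
We may assume that $v_i\rightharpoonup v$ in $L^2$, and that $|u_i|^{p+1}dx$ converges weakly to a finite measure on $\overline\om$. Let $S=\{x_1,\dots,x_N\}$ be the set, possibly empty, of its atoms of mass at least $(\va_0/2)^{n/2\sigma}$. Since $V_i^{n/2\sigma}\le|u_i|^{p+1}$, Lemma \ref{lem:local} applies near every point of $\overline\om\setminus S$. By a partition of unity, for every smooth $\zeta$ vanishing near $S$ and all large $i$,
\be\label{eq:away}
\|\zeta v_i\|\le C(\zeta)\|v_i\|_{H^{-1}}.
\ee

\emph{Step 1. We have $v=0$.} Since $n\ge4\sigma$, the functions $V_i$ are bounded in $L^2$. They tend to zero in measure, hence weakly in $L^2$. By \eqref{eq:away}, $|v_i|$ converges strongly in $L^2$ away from $S$. Thus $V_iv_i$ is bounded in $L^1$ and tends to zero in $L^1$ away from $S$. So we may assume that $V_iv_i\,dx\rightharpoonup\sum c_j\delta_{x_j}$.

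Given $\psi\in L^\infty(\om)$, let $\varphi\in H$ solve $(L-a-\lda)\varphi=\psi$ in $\om$. This is possible since $\lda\notin\Sigma$. Testing \eqref{eq:vi} with $\varphi$ and using (F2), we obtain
\be\label{eq:dirac}
\int_\om v\psi=\sum_{x_j\in\om}c_j\varphi(x_j).
\ee
In particular $|\sum c_j\varphi(x_j)|\le C\|\varphi\|_{H^{2\sigma}}$ for all $\varphi\in C_c^\infty(\om)$. Evaluation at a point is unbounded on $H^{2\sigma}$, because $2\sigma\le n/2$. Hence $c_j=0$ whenever $x_j\in\om$, and \eqref{eq:dirac} gives $v=0$. Consequently $\|v_i\|_{H^{-1}}\to0$, and
\be\label{eq:away2}
\|\zeta v_i\|\to0\quad\mbox{for every smooth $\zeta$ vanishing near }S.
\ee

\emph{Step 2. Choice of a vector field.} Let $0<\rho\ll\delta\ll1$. Put $y_j=x_j$ if $x_j\in\om$, and $y_j=x_j+\delta\,\mathbf n(x_j)$ if $x_j\in\pa\om$. Let $X=\sum_j\eta_j(x)(x-y_j)$, where $0\le\eta_j\le1$ is smooth, is supported in $B_{2\rho}(x_j)$, and equals $1$ in $B_\rho(x_j)$. Then $X\cdot\mathbf n\le0$ on $\pa\om$, and $|X\cdot\nabla a|\le\sigma\lda/2$.

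Choose $\chi_j,\chi_j'\in C_c^\infty(B_\rho(x_j))$ such that $\chi_j=1$ near $x_j$ and $\chi_j'=1$ near the support of $\chi_j$. Let $\zeta=1-\sum\chi_j$. In $B_\rho(x_j)$, the operator $\mathcal D$ is the generator of the dilations about $y_j$ which preserve $\|\cdot\|$. Hence $Q$ vanishes on pairs of functions supported in $B_\rho(x_j)$, and
\[
Q(v_i,v_i)=Q(\zeta v_i,\zeta v_i)+\sum_jQ\big(\chi_jv_i,(1-\chi_j')(1+\zeta)v_i\big).
\]
The two functions in each term of the sum are supported in fixed disjoint compact sets. By (F1) and \eqref{eq:away2},
\[
|Q(v_i,v_i)|\le C\|\zeta v_i\|^2+C\|v_i\|_{H^{-1}}^2\to0.
\]

\emph{Step 3. Conclusion.} Apply \eqref{eq:poh} to $u_i$ and divide by $|u_i|_2^2$. In the balls $B_\rho(x_j)$ we have $\dv X=n$. There the first integrand is at least $\sigma\lda v_i^2$ for large $i$, and the second is nonnegative by \eqref{eq:AR}. Outside these balls $\zeta=1$, and
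\[
\int_{\om\setminus\bigcup B_\rho(x_j)}(1+|u_i|^{p-1})v_i^2\le C\|\zeta v_i\|^2\to0.
\]
It follows that $\sigma\lda|v_i|_2^2\le o(1)$, which contradicts $|v_i|_2=1$.
\end{proof}

\section{Energy expansions near chains of bubbles}\label{sec:4}

Let $U(x)=c(n,\sigma)(1+|x|^2)^{-\nu/2}$ be normalized so that $LU=U^p$. Put
\[
E(u)=\frac12\|u\|^2-\frac1{p+1}\int_{\R^n}|u|^{p+1},\qquad\beta=E(U)=\frac\sigma n\|U\|^2.
\]
For $z=(\xi,\mu)\in\R^{n+1}_+$, let
\[
U_z(x)=\mu^{-\nu/2}U\Big(\frac{x-\xi}\mu\Big),\qquad Z_z^0=U_z,\qquad Z_z^l=\mu\,\pa_{z_l}U_z\quad(1\le l\le n+1).
\]
Then $|Z_z^l|\le CU_z$ and $|LZ_z^l|\le CU_z^p$. The first two eigenvalues of $Lv=\Lambda U_z^{p-1}v$ are $1$ and $p$, and their eigenspaces together are spanned by the $Z_z^l$; see, e.g., Chen--Frank--Weth \cite{CFW}. Thus there is $p_*>p$ such that, for $v\in\dot H^\sigma$,
\be\label{eq:gap}
\int U_z^{p-1}v^2\le\|v\|^2,\qquad\mbox{and}\qquad\int U_z^{p-1}v^2\le\frac1{p_*}\|v\|^2\quad\mbox{if }\langle v,Z^l_z\rangle=0\mbox{ for all }l.
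\ee

\begin{defn}
A chain of length $k\ge2$ is a tuple $b=(b_1,\dots,b_k)$ of points $b_i=(\xi_i,\mu)\in\R^{n+1}_+$, with a common $\mu$, such that $\xi_{i+1}-\xi_i=r_i\mu\,e_1$ for some $r_i>0$, $1\le i<k$. We set
\[
U_i=U_{b_i},\qquad W_b=\sum_{i=1}^k(-1)^iU_i,\qquad\overline U=\max_iU_i,\qquad\Theta=\Theta(b)=\sum_{i=1}^{k-1}r_i^{-\nu}.
\]
We write $v\perp b$ if $\langle v,Z_{b_i}^l\rangle=0$ for all $i$ and $l$.
\end{defn}

The chains of length $k$ form a manifold $\mathcal P_k$ of dimension $k+n$. \emph{Unless otherwise indicated, the constants in this section are independent of $k$.} Let $r_{ij}=|\xi_i-\xi_j|/\mu$. Jensen's inequality gives
\be\label{eq:jensen}
r_{ij}\ge|i-j|^{1+1/\nu}\,\Theta^{-1/\nu},\qquad\mbox{and hence}\qquad\sum_{j\ne i}\int U_i^pU_j\le C\sum_{j\ne i}r_{ij}^{-\nu}\le C\Theta\quad\mbox{for each }i.
\ee

\begin{lem}\label{lem:energy}
There exists $c_1>0$ such that, if $\Theta$ is small, then $|W_b|\le\overline U$,
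\[
E(W_b)\ge k\beta+c_1\Theta,\qquad\mbox{and}\qquad|E'(W_b)v|^2\le C\Theta^{1+\sigma'/\nu}\int\overline U^{p-1}v^2
\]
for all $v\in\dot H^\sigma$, where $\sigma'=\min\{\sigma,1\}$.
\end{lem}

\begin{proof}
By scaling we may assume $\mu=1$. Set $U_j=0$ for $j\notin\{1,\dots,k\}$, and $r_0=r_k=\infty$. Let $D_i$ be the slab, or half-space, in which $\xi_i$ is the nearest center. In $D_i$, the numbers $U_j(x)$ decrease as $j$ moves away from $i$ in either direction. Since the signs alternate, we have in $D_i$
\[
(-1)^iW_b=U_i-H_i,\qquad(-1)^iLW_b=U_i^p-K_i,
\]
where, with $N_i=U_{i-1}+U_{i+1}$,
\be\label{eq:leibniz}
0\le U_{i+1}-U_{i+2}\le H_i\le N_i\le2U_i,\qquad0\le K_i\le N_i^p.
\ee
In particular $|W_b|\le U_i$ in $D_i$. By Taylor's formula, in $D_i$ we have
\begin{gather}
\frac12W_bLW_b-\frac{|W_b|^{p+1}}{p+1}\ge\frac\sigma nU_i^{p+1}+\frac12U_i^pH_i-C\big(U_i^{p-1}N_i^2+U_iN_i^p\big),\label{eq:density}\\
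\big|LW_b-|W_b|^{p-1}W_b\big|\le CU_i^{p-1}N_i.\label{eq:residual}
\end{gather}
For $x\in D_i$ we have $|x-\xi_{i+1}|\ge\max\{r_i/2,|x-\xi_i|\}$, and similarly for $\xi_{i-1}$. Using $n\ge4\sigma$, we find
\[
\int_{D_i}\big(U_i^{p-1}N_i^2+U_iN_i^p\big)+\int_{\R^n\setminus D_i}U_i^{p+1}\le C\big(r_{i-1}^{-n}\ln r_{i-1}+r_i^{-n}\ln r_i\big).
\]
The sum of the right-hand sides is at most $C\sum r_i^{-\nu-\sigma'}\le C\Theta^{1+\sigma'/\nu}$. Together with \eqref{eq:residual} and the Cauchy--Schwarz inequality, this proves the estimate of $E'(W_b)$.

By \eqref{eq:leibniz}, there is $c_0>0$ such that for $i<k$
\[
\int_{D_i}U_i^pH_i\ge\int_{B_1(\xi_i)}U_i^p(U_{i+1}-U_{i+2})\ge c_0\big(r_i^{-\nu}-(r_i+r_{i+1})^{-\nu}\big)-Cr_i^{-\nu-1}.
\]
By convexity, $(r_i+r_{i+1})^{-\nu}\le2^{-\nu-1}(r_i^{-\nu}+r_{i+1}^{-\nu})$. Integrating \eqref{eq:density} and summing over $i$, we get
\[
E(W_b)\ge k\beta+\frac{c_0}2(1-2^{-\nu})\Theta-C\Theta^{1+\sigma'/\nu}.
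\]
The lemma follows.
\end{proof}

\begin{lem}\label{lem:form}
Let $\va>0$. If $\Theta(b)$ is small, depending on $\va$, there is a linear map $S_b:\dot H^\sigma\to L^2(\R^n)^k$ such that
\begin{itemize}
\item[(i)] $\int\overline U^{p-1}v^2\le\|S_bv\|_{L^2}^2+\va\|v\|^2$ if $v\perp b$;
\item[(ii)] $\|S_bv\|_{L^2}^2\le(\frac1{p_*}+\va)\|v\|^2$ for all $v$;
\item[(iii)] $\|S_bv\|_{L^2}^2\le C(\va)k\mu^\nu\|v\|^2_{L^\infty}$ for all bounded $v$.
\end{itemize}
\end{lem}

\begin{proof}
By scaling we may assume $\mu=1$. Let $R\ge1$ and $\Theta\le1$. Let $\Pi_i$ be the orthogonal projection of $\dot H^\sigma$ onto the span of the $Z_{b_i}^l$. Define
\[
S_iv=\mathbf 1_{B_R(\xi_i)}U_i^{\frac{p-1}2}v,\qquad S_bv=\big(S_i(1-\Pi_i)v\big)_{i=1}^k.
\]

Let $\delta(x)=\min_i|x-\xi_i|$ and $V=\overline U^{p-1}\mathbf 1_{\{\delta\ge R\}}$, so that $V\le C\delta^{-4\sigma}$. For (i), it suffices to show that $\int Vv^2\le\va\|v\|^2$ when $R$ is large. We use the Fefferman--Phong inequality, see Sawyer--Wheeden \cite[Theorem 1]{SW}: for $1<q\le n/2\sigma$,
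\be\label{eq:FP}
\int Vv^2\le C\sup_{x,r}\Big(r^{2\sigma q-n}\int_{B_r(x)}V^q\Big)^{1/q}\|v\|^2.
\ee
Let $\vartheta=\nu/(\nu+1)$ and $2\sigma q=n-\vartheta$. The part of $B_r(x)$ where $\delta\ge r$ contributes at most $CR^{-2\sigma q}$ to the expression in parentheses. The rest contributes only if $r>R$, and it involves only the centers in $B_{2r}(x)$. By \eqref{eq:jensen}, there are at most $Cr^\vartheta$ of them. So this part contributes at most
\[
Cr^{-\vartheta}r^{\vartheta}\int_{|y|\ge R}|y|^{-4\sigma q}\,dy=CR^{2\vartheta-n}.
\]
As $2\vartheta<2\le n$, we can fix $R=R(\va)$ for which (i) holds.

By \eqref{eq:gap}, $\|S_i\|\le1$, and the diagonal blocks of $S_bS_b^*$ have norm at most $1/p_*$. Let $\Theta$ be so small that $r_{ij}\ge4R$ for $i\neq j$. The kernel of $L^{-1}$ is a multiple of $|x-y|^{-\nu}$. Together with the pointwise bounds of $Z^l_z$ and $LZ^l_z$, this gives
\[
\|S_iS_j^*\|+\|S_i\Pi_j\|+\|\Pi_i\Pi_j\|\le C(R)\,r_{ij}^{-\nu}\quad\mbox{for }i\ne j.
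\]
So the $(i,j)$ block of $S_bS_b^*$ has norm at most $C(R)r_{ij}^{-\nu}$. By Schur's test and \eqref{eq:jensen}, $\|S_b\|^2\le1/p_*+C(R)\Theta$. This gives (ii).

Finally, $\|S_iv\|_{L^2}+\|\Pi_iv\|\le C(R)\|v\|_{L^\infty}$, which gives (iii).
\end{proof}

From now on we assume the hypotheses of Theorem \ref{thm:2}. They imply
\be\label{eq:dim}
2\sigma(1+1/\nu)>1.
\ee
This is clear if $\sigma\ge1/2$. If $2\le n\le6\sigma$, it follows from $2\sigma\ge2/3$ and $2\sigma/\nu\ge1/2$.

Fix a compact interval $J\subset(0,\infty)\setminus\Sigma$ and a number $p_1\in(p,p_*)$. Let $Y$ be the span of the eigenfunctions of $L-a$ whose eigenvalues lie below $J$. It may be $\{0\}$. Let $\pi_Y$ be the $L^2(\om)$ projection onto $Y$, and $Y^\perp=H\cap\ker\pi_Y$. There is $\gamma>0$ such that $2\gamma\le1-p_1/p_*$ and, for all $\lda\in J$,
\be\label{eq:split}
\|u\|^2-\int_\om(a+\lda)u^2\ \begin{cases}\ge\gamma\|u\|^2&\mbox{if }u\in Y^\perp,\\ \le-\gamma\|u\|^2&\mbox{if }u\in Y.\end{cases}
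\ee
For $u\in\dot H^\sigma$ and $b\in\mathcal P_k$, let $\varrho(u,b)=\Theta(b)+\|u-W_b\|^2$. Given $\eta>0$, define
\[
\mathcal B_k=\big\{(u,b)\in Y^\perp\times\mathcal P_k:\ u-W_b\perp b,\ \varrho(u,b)\le\eta\big\}.
\]
Note that the bubbles in $W_b$ are neither cut off nor projected. The boundary condition is imposed on $u$ alone.

\begin{prop}\label{prop:lower}
There exists $c_2>0$ such that, for every small $\eta>0$, there is a sequence $\va_k\to0^+$ with the following properties. Let $k$ be large, $\lda\in J$ and $(u,b)\in\mathcal B_k$. Then
\begin{itemize}
\item[(i)] $|\xi_i|\le C$ for all $i$, and $\mu\le Ck^{-1-1/\nu}$;
\item[(ii)] $I_{\lda,T}(u)\ge k\beta+c_2\varrho(u,b)-\va_k$ for all $T\in[1,\infty]$;
\item[(iii)] if $T<\infty$ and $\mu\le\mu_0$, then $I_{\lda,T}(u)\ge k\beta+1$. Here $\mu_0>0$ depends on $k$ and $T$, but not on $\lda$, $u$ or $b$.
\end{itemize}
\end{prop}

\begin{proof}
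Write $v=u-W_b$ and $\varrho=\varrho(u,b)$.

(i) Outside $\om$ we have $v=-W_b$. In $B_\mu(\xi_i)$ we have $|W_b|\ge c\mu^{-\nu/2}$ by \eqref{eq:leibniz}. Since $\|v\|^2\le\eta$, the Sobolev inequality shows that at least half of $B_\mu(\xi_i)$ lies in $\om$. Hence $\mu$ and the $\xi_i$ are bounded. Now \eqref{eq:jensen}, applied to $r_{1k}$, gives the bound of $\mu$.

By (i), \eqref{eq:dim} and $|W_b|\le\overline U$, for every fixed $R$ we have
\be\label{eq:Wsmall}
\int_{B_R}W_b^2\le C(R)k\mu^{2\sigma}|\ln\mu|\to0\quad\mbox{and}\quad k\mu^\nu\to0\qquad\mbox{as }k\to\infty,
\ee
uniformly on $\mathcal B_k$.

(ii) It suffices to consider $T=\infty$. For real $s$ and $t$,
\[
\frac{|s+t|^{p+1}}{p+1}\le\frac{|s|^{p+1}}{p+1}+|s|^{p-1}st+\frac{p_1}2|s|^{p-1}t^2+C|t|^{p+1}.
\]
We apply Lemma \ref{lem:energy}, and Lemma \ref{lem:form} with $p_1\va=\gamma/2$. This yields
\be\label{eq:expand}
I_{\lda,\infty}(u)\ge k\beta+c_1\Theta+\frac12\mathcal Q-\frac\gamma4\|v\|^2-C\big(\eta^{\frac{\sigma'}{2\nu}}+\eta^{\frac{p-1}2}\big)\varrho,
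\ee
where
\[
\mathcal Q=\|v\|^2-p_1\|S_bv\|_{L^2}^2-\int_\om(a+\lda)u^2.
\]
We claim that $\mathcal Q\ge\gamma\|v\|^2-o(1)$ as $k\to\infty$, uniformly on $\mathcal B_k$ and $J$. For small $\eta$, the claim and \eqref{eq:expand} give (ii) with $c_2=\frac12\min\{c_1,\gamma/4\}$.

To prove the claim, take any sequence of $(u,b,\lda)$ with $k\to\infty$. We may assume that $v\rightharpoonup\bar v$ in $\dot H^\sigma$, and hence $v\to\bar v$ in $L^2_{loc}$. By \eqref{eq:Wsmall}, also $u\to\bar v$ in $L^2_{loc}$. Thus $\bar v$ vanishes outside $\om$, and $\bar v\in Y^\perp$. By Lemma \ref{lem:form} (ii) and (iii), \eqref{eq:Wsmall} and the density of bounded functions, $\|S_b\bar v\|_{L^2}\to0$. Moreover $\|v\|^2=\|\bar v\|^2+\|v-\bar v\|^2+o(1)$. Therefore, by \eqref{eq:split},
\[
\mathcal Q\ge\|\bar v\|^2-\int_\om(a+\lda)\bar v^2+\Big(1-\frac{p_1}{p_*}-\frac\gamma2\Big)\|v-\bar v\|^2-o(1)\ge\gamma\|v\|^2-o(1).
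\]

(iii) Since $\langle v,W_b\rangle=0$ and $\beta\le\frac14\|U\|^2$, \eqref{eq:jensen} gives
\[
\frac12\|u\|^2\ge\frac12\|W_b\|^2\ge\frac k2(\|U\|^2-C\eta)\ge\frac32k\beta.
\]
Also $F_T(u)\le C(T)|W_b|^{p_0+1}+C|v|^{p+1}$. For fixed $k$, $|W_b|_{p_0+1}\to0$ as $\mu\to0$. Hence $I_{\lda,T}(u)\ge\frac32k\beta-C$ for $\mu\le\mu_0(k,T)$, with $C$ independent of $k$ and $T$. This proves (iii) for large $k$.
\end{proof}

\section{A linking theorem}\label{sec:5}

Let $k=2^m$. We regard the words in the letters $\pm1$ of length at most $m$ as the vertices of a binary tree. There are $k-1$ words $w$ of length $|w|<m$, including the empty one, and $k$ leaves $\ell=\ell_1\cdots\ell_m$. We call $\ell_m$ the sign of $\ell$. For $\theta=(\theta_w)_{|w|<m}\in(\mathbb S^n)^{k-1}$, define
\[
P_\ell(\theta)=\sum_{j=1}^m4^{-j}\,\ell_j\,\theta_{\ell_1\cdots\ell_{j-1}}\in\R^{n+1}.
\]
Then $|P_\ell|\le1/3$, and $|P_\ell-P_{\ell'}|\ge4^{-m}$ for $\ell\ne\ell'$. If $\overline P_w$ is the average of $P_\ell$ over the leaves beginning with $w$, then
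\be\label{eq:recover}
\overline P_{w+}-\overline P_{w-}=2\cdot4^{-|w|-1}\theta_w.
\ee
Thus $\theta\mapsto(P_\ell)_\ell$ is an embedding. Let $M$ be its image.

For $|w|\le m-2$, consider the permutation of the leaves which changes the letter following $w$ in each leaf beginning with $w$. It preserves the signs of the leaves. It also preserves $M$, where it replaces $\theta_w$ by $-\theta_w$ and exchanges the variables of the two subtrees below $w$. Let $G$ be the group generated by these permutations. It acts freely on $M$, because the points $P_\ell$ are distinct. For a small $\tau>0$, let
\[
A=\Big(M\times[1-\tau,1+\tau]^k\Big)\big/G\ \times\ \{y\in Y:\|y\|\le1\},
\]
where $G$ also permutes the coordinates $t_\ell$ of the cube. This is a compact manifold with corners, and
\be\label{eq:dimA}
\dim A+\dim\mathcal P_k=n(k-1)+k+\dim Y+(k+n)=(n+2)k+\dim Y.
\ee
Its boundary $\pa A$ consists of the points where $\|y\|=1$ or some $t_\ell=1\pm\tau$.

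Fix a ball $B_\rho(x_0)\subset\om$, and $\chi\in C_c^\infty(\om)$ equal to $1$ in $B_{\rho/2}(x_0)$. For a small $\kappa>0$ and $P_\ell=(P_\ell',P_\ell'')\in\R^n\times\R$, put
\[
z_\ell=\big(x_0+\rho P_\ell',\ \kappa^{1+P_\ell''}\big)\in\R^{n+1}_+.
\]
For $\alpha=([\theta,t],y)\in A$, define
\[
g(\alpha)=\sum_\ell\ell_m\,t_\ell\,U_{z_\ell}\in\dot H^\sigma,\qquad h_0(\alpha)=y+\chi g(\alpha)\in H.
\]
In this section, $o(1)$ refers to $\kappa\to0$ with $k$ fixed, and is uniform on $A$ and $J$. Let $d_{\mathbb H}$ be the hyperbolic distance in $\R^{n+1}_+$. The scales of the $z_\ell$ tend to zero, and $d_{\mathbb H}(z_\ell,z_{\ell'})\to\infty$ for $\ell\ne\ell'$. Hence $\|(1-\chi)g\|+|g|_2=o(1)$, and the bubbles decouple from each other and from $y$:
\be\label{eq:upper}
I_{\lda,\infty}(h_0(\alpha))=I_{\lda,\infty}(y)+\sum_\ell E(t_\ell U)+o(1)\le-\frac\gamma2\|y\|^2+\sum_\ell E(t_\ell U)+o(1).
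\ee
Recall that $E(tU)<\beta$ for $0<t\ne1$.

For a continuous map $h:A\to H$, define $\Phi_h:A\times\mathcal P_k\to\R^{(n+2)k}\times Y$ by
\[
\Phi_h(\alpha,b)=\Big(\big(\langle h(\alpha)-W_b,Z_{b_i}^l\rangle\big)_{i,l},\ \pi_Yh(\alpha)\Big),
\]
and let $\mathcal U_h=\{(\alpha,b):\alpha\notin\pa A,\ \varrho(h(\alpha),b)<\eta\}$. A zero of $\Phi_h$ in $\mathcal U_h$ gives a point $(h(\alpha),b)$ of $\mathcal B_k$. By \eqref{eq:dimA}, the mod $2$ degree $\deg_2(\Phi_h,\mathcal U_h,0)$ is defined whenever these zeros form a compact set. It is invariant under homotopies, defined on open subsets of $[0,1]\times(A\setminus\pa A)\times\mathcal P_k$, whose zero sets are compact.

\begin{lem}\label{lem:degree}
Let $\tau$ and $\eta$ be small, independently of $k$. Then for $\kappa$ small, depending on $k$, the degree $\deg_2(\Phi_{h_0},\mathcal U_{h_0},0)$ is defined and equals $1$.
\end{lem}

\begin{proof}
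For $0\le s\le1$, let $g_s=(1-s)g+sh_0$ and
\[
\Phi^s(\alpha,b)=\Big(\big(\langle g_s(\alpha)-W_b,Z_{b_i}^l\rangle\big)_{i,l},\ y+s\pi_Y(\chi g(\alpha))\Big).
\]
Then $\Phi^1=\Phi_{h_0}$.

\emph{Step 1. Location of the zeros.} Suppose that $\Phi^s(\alpha,b)=0$ and $\varrho(g_s(\alpha),b)\le\eta$. Then $y=s\,o(1)$, and so
\be\label{eq:zero}
\langle g(\alpha)-W_b,Z_{b_i}^l\rangle=s\,o(1)\quad\mbox{for all }i,l.
\ee
The function $K(z,z')=\langle U_z,U_{z'}\rangle/\|U\|^2$ is invariant under translations and dilations. It takes values in $(0,1]$, equals $1$ only if $z=z'$, and tends to $0$ as $d_{\mathbb H}(z,z')\to\infty$. Given $i$, let $\ell=\ell(i)$ be a leaf for which $z_\ell$ is nearest to $b_i$. Then $K(z_{\ell'},b_i)=o(1)$ for all other leaves $\ell'$. By \eqref{eq:zero} with $l=0$ and \eqref{eq:jensen},
\[
\ell_m\,t_\ell\,K(z_\ell,b_i)=(-1)^i+O(\eta)+o(1).
\]
Hence $\ell(i)$ has sign $(-1)^i$, and
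\[
\delta_i:=d_{\mathbb H}(z_{\ell(i)},b_i)+|t_{\ell(i)}-1|
\]
is as small as we wish if $\tau$, $\eta$ and $\kappa$ are small. As the points $b_i$ are far apart, $i\mapsto\ell(i)$ is a bijection.

The differential of $(t,z)\mapsto(\langle tU_z-U_i,Z^l_{b_i}\rangle)_l$ at $(1,b_i)$ is, after scaling, the Gram matrix of the $Z_{b_i}^l$. This is a fixed invertible matrix. For $j\ne i$, we have the pointwise bound $|t_{\ell(j)}U_{z_{\ell(j)}}-U_j|\le C\delta_jU_j$. Therefore \eqref{eq:zero} and \eqref{eq:jensen} give
\[
\delta_i\le C\sum_{j\ne i}\delta_j\int U_i^pU_j+s\,o(1)\le C\eta\max_j\delta_j+s\,o(1),
\]
with $C$ independent of $k$. So $\max_i\delta_i=s\,o(1)$.

It follows that $\varrho(g_s(\alpha),b)=o(1)$, that $\alpha$ stays away from $\pa A$, and that $b$ stays in a compact subset of $\mathcal P_k$ depending on $\kappa$. Thus the homotopy $\Phi^s$ has a compact zero set in $\{\alpha\notin\pa A,\ \varrho(g_s(\alpha),b)<\eta\}$. It remains to compute the degree of $\Phi^0$.

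\emph{Step 2. $\Phi^0$ has exactly one zero.} By step 1, at a zero of $\Phi^0$ we have $y=0$, $t_\ell=1$ and $z_{\ell(i)}=b_i$. So the points $P_\ell$ lie on a line parallel to $e_1$, and their signs read $-,+,-,+,\dots$ from left to right. By \eqref{eq:recover}, $\theta_w=\pm e_1$ for all $w$. Acting by $G$, starting from the root, we can arrange that $\theta_w=e_1$ for all $|w|\le m-2$.

If $|w|=m-1$, the two leaves $w-$ and $w+$ are neighbors on the line. These pairs partition the leaves, so each of them occupies two places $2j-1$ and $2j$. The pattern of signs then forces $\theta_w=e_1$. Conversely, the point with $\theta_w=e_1$ for all $w$, $t_\ell=1$ and $y=0$ gives a zero.

\emph{Step 3. This zero is non-degenerate.} Let $(\dot\theta,\dot t,\dot y,\dot b)$ lie in the kernel of the differential of $\Phi^0$. Then $\dot y=0$. The variation of $g-W_b$ is a linear combination of the $Z^l_{b_i}$ which is orthogonal to all of them, and so it vanishes. The $Z_{b_i}^l$ are linearly independent by \eqref{eq:jensen}. Hence $\dot t=0$ and $\dot z_{\ell(i)}=\dot b_i$. Thus all the differences $\dot P_\ell-\dot P_{\ell'}$ are parallel to $e_1$, and by \eqref{eq:recover} so is each $\dot\theta_w$. But $\dot\theta_w$ is tangent to $\mathbb S^n$ at $e_1$. Therefore $\dot\theta=0$ and $\dot b=0$. The lemma is proved.
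\end{proof}

We now fix the parameters. First, fix $\tau$ and $\eta$ for which Proposition \ref{prop:lower} and Lemma \ref{lem:degree} hold, and let
\[
d=\frac12\min\Big\{1,\ c_2\eta,\ \frac\gamma2,\ \beta-E((1-\tau)U),\ \beta-E((1+\tau)U)\Big\}>0.
\]
Next, let $k=2^m$ be so large that Proposition \ref{prop:lower} applies, $\va_k<d/2$ and $k\beta>1$. By \eqref{eq:upper}, we can fix $\kappa$ so small that Lemma \ref{lem:degree} holds and, for $\lda\in J$ and $T=\infty$,
\be\label{eq:levels}
\max_AI_{\lda,T}\circ h_0\le k\beta+\va_k,\qquad\max_{\pa A}I_{\lda,T}\circ h_0\le k\beta-d.
\ee
By (F2), $h_0(A)$ is bounded in $L^\infty$. Hence \eqref{eq:levels} holds for all $T\ge T_k$, for some finite $T_k$.

Let $\bar\lda=\max J$. For $T_k\le T<\infty$, let $\Gamma_{k,T}$ be the set of maps $h\in C(A,H)$ which are homotopic to $h_0$, relative to $\pa A$, within the set
\[
\{u\in H:I_{\bar\lda,T}(u)<k\beta+d\}.
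\]
This class does not depend on $\lda$. Define
\[
c_{k,T}(\lda)=\inf_{h\in\Gamma_{k,T}}\max_AI_{\lda,T}\circ h,\qquad\lda\in J.
\]

\begin{prop}\label{prop:link}
The function $c_{k,T}$ is nonincreasing, and $|c_{k,T}(\lda)-k\beta|\le\va_k$ for all $\lda\in J$.
\end{prop}

\begin{proof}
The monotonicity is clear, and the upper bound follows from \eqref{eq:levels}. Let $h_s$, $0\le s\le1$, be a homotopy as in the definition of $\Gamma_{k,T}$. Consider the closed set
\[
\mathcal Z=\{(s,\alpha,b)\in[0,1]\times A\times\mathcal P_k:(h_s(\alpha),b)\in\mathcal B_k\}.
\]
We apply Proposition \ref{prop:lower} with $\lda=\bar\lda$. By (i) and (iii), on $\mathcal Z$ we have $\mu_0\le\mu\le C$ and $|\xi_i|\le C$. Since also $\Theta(b)\le\eta$, the set $\mathcal Z$ is compact. By (ii), on $\mathcal Z$ we have
\[
c_2\,\varrho(h_s(\alpha),b)<d+\va_k<c_2\eta,\qquad I_{\bar\lda,T}(h_s(\alpha))\ge k\beta-\va_k>k\beta-d.
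\]
The second inequality and \eqref{eq:levels} show that $\alpha\notin\pa A$. Hence $\mathcal Z$ is precisely the set of zeros of $\Phi_{h_s}$ in $\mathcal U_{h_s}$, $0\le s\le1$. By homotopy invariance and Lemma \ref{lem:degree}, $\Phi_{h_1}$ has a zero $(\alpha,b)\in\mathcal U_{h_1}$. By Proposition \ref{prop:lower} (ii), $I_{\lda,T}(h_1(\alpha))\ge k\beta-\va_k$ for every $\lda\in J$.
\end{proof}

\section{Proof of the main theorems}\label{sec:6}

\begin{lem}\label{lem:mono}
Suppose that $c_{k,T}$ is differentiable at an interior point $\lda$ of $J$, and that $|c_{k,T}'(\lda)|<\delta$. Then $I_{\lda,T}$ has a critical point $u$ with $I_{\lda,T}(u)=c_{k,T}(\lda)$ and $|u|_2^2\le2\delta$.
\end{lem}

\begin{proof}
Write $I=I_{\lda,T}$, $c=c_{k,T}(\lda)$ and $\mathcal K=\{u\in H:|u|_2^2\le2\delta\}$. Suppose that $\mathcal K$ contains no critical point at level $c$. By the Palais--Smale property stated after \eqref{eq:bounded}, there is $r\in(0,d/2)$ such that $\|I'(u)\|\ge r$ whenever $|I(u)-c|\le r$ and $\operatorname{dist}(u,\mathcal K)\le r$. The quantitative deformation lemma \cite[Lemma 2.3]{W} then provides $r'\in(0,r)$ and a deformation $D_s$ of $H$, $0\le s\le1$, with $D_0=\mathrm{id}$, along which $I$ does not increase, which fixes $\{I<c-r\}$, and such that
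\[
D_1\big(\mathcal K\cap\{I\le c+r'\}\big)\subset\{I\le c-r'\}.
\]
Let $|c_{k,T}'(\lda)|<\delta'<\delta$. For $\lda'<\lda$ close to $\lda$, there is $h\in\Gamma_{k,T}$ with
\[
\max_AI_{\lda',T}\circ h\le c+\delta'(\lda-\lda')\le c+r'.
\]
We have $I(u)=I_{\lda',T}(u)-\frac12(\lda-\lda')|u|_2^2$. Thus $I\le c+r'$ on $h(A)$, and $I\le c-(\delta-\delta')(\lda-\lda')$ on $h(A)\setminus\mathcal K$. It follows that $\max_AI\circ D_1\circ h<c$.

On the other hand, $I_{\bar\lda,T}\le I\le c+r'<k\beta+d$ on $D_s(h(A))$. Moreover $D_s$ fixes $h(\pa A)$, by \eqref{eq:levels} and Proposition \ref{prop:link}. Hence $D_1\circ h\in\Gamma_{k,T}$, which contradicts the definition of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Since $H$ is compactly embedded in $L^2(\om)$, this is Proposition \ref{prop:nonzero} with $T_i=\infty$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
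The set $\Sigma$ is countable, and $(0,\infty)\setminus\Sigma$ is a countable union of compact intervals. So it suffices to consider almost every $\lda$ in one such interval $J$. Let $k$ run through the large powers of $2$, and $T$ through the integers with $T\ge T_k$. By Proposition \ref{prop:link}, all the functions $c_{k,T}$ are differentiable outside a common null set, and
\[
\int_J|c_{k,T}'(\lda)|\,d\lda\le2\va_k.
\]
Applying Fatou's lemma twice, we obtain
\be\label{eq:fatou}
\liminf_{k\to\infty}\ \liminf_{T\to\infty}|c_{k,T}'(\lda)|=0\quad\mbox{for almost every }\lda\in J.
\ee

Fix an interior point $\lda$ of $J$ satisfying \eqref{eq:fatou}, and let $\delta>0$. There exist $k$ and a sequence $T^{(i)}\to\infty$ such that $|c'_{k,T^{(i)}}(\lda)|<\delta$. Lemma \ref{lem:mono} gives critical points $w_i$ of $I_{\lda,T^{(i)}}$ with
\[
|w_i|_2^2\le2\delta,\qquad0<I_{\lda,T^{(i)}}(w_i)\le k\beta+1.
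\]
They are nonzero, and they are bounded in $H$ by \eqref{eq:bounded}. After passing to a subsequence, $w_i\to u$ weakly in $H$, strongly in $L^2$ and almost everywhere. The functions $f_{T^{(i)}}(w_i)$ are bounded in $L^{(p+1)/p}$ and converge almost everywhere to $|u|^{p-1}u$. Hence $u$ solves \eqref{eq:main}. By Proposition \ref{prop:nonzero},
\[
0<|u|_2^2\le2\delta.
\]

Taking $\delta=1/j$, we obtain nontrivial solutions $u_j$ of \eqref{eq:main} with $|u_j|_2\to0$. By Theorem \ref{thm:3}, no subsequence of $\{u_j\}$ is bounded in $H$. Therefore
\[
\int_\om|u_j|^{p+1}=\|u_j\|^2-\int_\om(a+\lda)u_j^2\to\infty.
\]
This proves Theorem \ref{thm:2}, and hence Theorem \ref{thm:1}.
\end{proof}

\end{document}
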